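\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\IF}{\mathcal{I}_{\mathcal{P}}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\T}{^{\mathsf{T}}}
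\newcommand{\op}{_{\mathrm{op}}}
\newcommand{\cx}{\preceq_{\mathrm{cx}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{The van Trees inequality for every convex loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a finite-sample information inequality that holds for all convex losses, in every dimension, with the Gaussian constants of H\'ajek and Le Cam. If the joint score of the model and the prior is dominated in convex order by a Gaussian vector, then the centered error of any estimator dominates the Gaussian vector with the inverse covariance. If the first domination holds only up to an error $\delta$, the second holds up to the same $\delta$. The model need only be differentiable in quadratic mean along canonical directions. In dimension at least two the inequality fails for bowl-shaped losses, but a dimension-free lower-deviation bound remains true. We deduce a local asymptotic minimax theorem in growing dimension, with the sharp constant for all norms simultaneously and without any expansion of the likelihood. As an illustration, a $k\times k$ Gaussian sample covariance matrix is asymptotically minimax in every norm as soon as $k=o(n)$.
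\end{abstract}

\section{Introduction}

Statisticians have two standard routes to lower bounds with exact constants. The local asymptotic minimax [LAM] theorem (\citealp{Haj72}; \citealp[Theorem~8.11]{vdV98}) covers a large class of losses, but it is a limit statement in fixed dimension and rests on local asymptotic normality. The van Trees inequality (\citealp{vT68,GiLe95}) holds at every sample size and in every dimension, and involves only first derivatives of the model. \citet{GaSt24} proved it under intrinsic assumptions, namely differentiability in quadratic mean along canonical directions, and derived a LAM theorem from it. Their theorem is restricted to quadratic losses, a restriction that they attribute to the nature of the inequality. The known extensions to other losses, reviewed in Section~\ref{sec:comparison}, are either scalar or lose the Gaussian constant.

We show that the two routes can be merged for all convex losses. The van Trees inequality inverts a second moment: if the joint score has covariance at most $J$, then the error has covariance at least $J^{-1}$. Our main result (Theorem~\ref{th:main}) implies that the same inversion holds in the convex order $\cx$:
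\begin{equation}\label{eq:intro}
\text{joint score}\;\cx\;\cN(0,J)
\qquad\Longrightarrow\qquad
\cN\bigl(0,J^{-1}\bigr)\;\cx\;\text{centered error}.
\end{equation}
The theorem is quantitative. After normalization, the defect in the conclusion is at most the defect in the hypothesis, whatever the dimension. The assumptions are those of \citet{GaSt24}, and the proof (Section~\ref{sec:proof}) is short: it replaces the Cauchy--Schwarz inequality by two estimates along the heat flow.

Section~\ref{sec:beyond} examines non-convex losses. The analog of~\eqref{eq:intro} for the probabilities of balls is false in every dimension larger than one. Nevertheless, no estimator can beat the Gaussian risk in a norm by more than a Gaussian fluctuation, except with small probability.

To apply~\eqref{eq:intro}, one has to dominate a score by a slightly inflated Gaussian vector, which is much easier than approximating a likelihood. Section~\ref{sec:scores} provides the tools. Section~\ref{sec:LAM} then gives a LAM theorem for an $s$-dimensional target, valid for $s\log s=o(n)$ when the scores have size $\sqrt s$. It also treats covariance estimation, where the number of parameters may far exceed $n$.

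\section{Version in convex order}

We use the framework of \citet[Section~3]{GaSt24}. The model $\cP=(\P_\theta)_{\theta\in\Theta}$ is indexed by an open set $\Theta\subseteq\R^p$. It has jointly measurable densities $f_\theta(x)$ with respect to a $\sigma$-finite measure $\mu$, and $\xi_\theta=\sqrt{f_\theta}$. A statistic $S$ with values in $\R^s$ estimates $\psi(\theta)$, and $\nabla\psi$ is the $p\times s$ matrix $(\partial_i\psi_j)$. We write $|\cdot|$ for the Euclidean norm and $\|Y\|_2=(\E|Y|^2)^{1/2}$. The letters $Z$ and $G$ denote standard Gaussian vectors in $\R^s$, and $G$ is always independent of the other variables. The letter $C$ denotes a universal constant whose value may change.

\begin{definition}[scores; nice functions]
The model is differentiable along canonical directions at $\theta$ if each map $t\mapsto\xi_{\theta+te_i}\in L^2(\mu)$ has a derivative $\dot\xi_{\theta,i}$ at $t=0$. Its score is $\sigma_\theta=2\dot\xi_\theta/\xi_\theta$, of which we fix a jointly measurable version, and its Fisher information is $\IF(\theta)=\E_\theta[\sigma_\theta\sigma_\theta\T]$. A function on an open set is \emph{nice} if it is locally absolutely continuous along almost every line parallel to a coordinate axis.
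\end{definition}

We write $Y\cx Y'$ if $\E V(Y)\leq\E V(Y')$ for all convex $V$. By \citet{Str65}, this holds if and only if $Y=\E[Y'\mid Y]$ for some coupling. The following measure of failure is the barycentric transport cost of \citet{GRST17}.

\begin{definition}[defect of convex order]
For square-integrable random vectors $Y$ and $Y'$,
\[
\D(Y,Y')=\inf\,\bigl\|Y-\E[Y'\mid Y]\bigr\|_2\,,
\]
where the infimum is over all couplings of their laws.
\end{definition}

Thus $\D(Y,Y')=0$ when $Y\cx Y'$, and $\D$ never exceeds the quadratic Wasserstein distance.

\subsection{Statement}

Let $\theta$ be drawn from a prior $\Q$ with density $q$, and let $X\sim\P_\theta$. The symbols $\P$ and $\E$ refer to the joint law. The \emph{joint score} is
\[
\sigma=\sigma_\theta(X)+\frac{\nabla q(\theta)}{q(\theta)}\,.
\]
Its covariance matrix is the denominator of the van Trees inequality.

\begin{assumption}[regularity]\label{ass:main}
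The density $q$ is continuous and nice, and tends to $0$ when the boundary of $\Theta$ is approached along a canonical direction. The model is differentiable along canonical directions at every point of $\{q>0\}$. The function $\psi$ is nice. The variables $|S|^2$, $|\psi(\theta)|^2$, $|\nabla\psi(\theta)|$, $\Tr\IF(\theta)$ and $|\nabla q(\theta)/q(\theta)|^2$ are $\P$-integrable.
\end{assumption}

\begin{theorem}\label{th:main}
Under Assumption~\ref{ass:main}, let $\Lambda$ be a $p\times s$ matrix such that $A=\Lambda\T\nabla\psi(\theta)$ satisfies $A+A\T\succcurlyeq2I_s$ almost surely. Set
\[
U=S(X)-\psi(\theta)\,,\qquad\rho=\Lambda\T\sigma\,,\qquad\delta=\D(\rho,Z)\,.
\]
Then
\begin{equation}\label{eq:main}
\D(Z,\,U-\E U)\leq\delta\,.
\end{equation}
Consequently, for every convex $\ell:\R^s\to\R$ such that $\nabla\ell(Z)$ is square-integrable and centered,
\begin{equation}\label{eq:loss}
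\int_\Theta\E_\theta\bigl[\ell\bigl(S-\psi(\theta)\bigr)\bigr]\,\mathrm{d}\Q(\theta)
\;\geq\;\E\,\ell(Z)-\delta\,\|\nabla\ell(Z)\|_2\,.
\end{equation}
\end{theorem}

The condition on $\Lambda$ fixes the normalization. To estimate $\theta$ itself, apply the theorem to $J^{1/2}S$ and $J^{1/2}\theta$ with $\Lambda=J^{-1/2}$. The case $\delta=0$ is then~\eqref{eq:intro}.

The gradient $\nabla\ell(Z)$ is centered whenever $\ell$ is even. More generally, it is centered once $\ell$ is translated so that $a\mapsto\E\,\ell(a+Z)$ is minimal at $0$. If $\ell$ is a seminorm with Lipschitz constant $\varsigma$, then it dominates the modulus of a linear form of norm $\varsigma$, so that
\begin{equation}\label{eq:norm}
\|\nabla\ell(Z)\|_2\leq\varsigma\leq\sqrt{\pi/2}\;\E\,\ell(Z)\,.
\end{equation}
In that case the relative error in~\eqref{eq:loss} is at most $\sqrt{\pi/2}\,\delta$.

\begin{remark}\label{rk:trunc}
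If $\ell\geq0$ and $\psi$ is bounded, then~\eqref{eq:loss} needs no moment assumption on $S$: apply it to $S\one_{\{|S|\leq r\}}$ and let $r\to\infty$.
\end{remark}

\begin{remark}[sharpness]
In a Gaussian shift model with a Gaussian prior, one has $\delta=0$ after normalization, and the posterior mean gives equality in~\eqref{eq:loss} for every $\ell$. The factor $1$ in~\eqref{eq:main} is also optimal. Take no data, $S=0$, $\psi(\theta)=\theta$, $\Lambda=I_s$ and $\Q=\cN(0,\kappa^{-2}I_s)$ with $\kappa>1$. The two sides of~\eqref{eq:main} equal $(1-1/\kappa)\sqrt s$ and $(\kappa-1)\sqrt s$, and their ratio tends to $1$ as $\kappa\downarrow1$.
\end{remark}

\subsection{Comparison to earlier inequalities}\label{sec:comparison}

The closest predecessor is the spread inequality of \citet{Kla89}. For a scalar parameter, it bounds the distances between the quantiles of the error from below in terms of the law of the joint score. When $s=1$ and $\delta=0$, it gives more than~\eqref{eq:main}. Its proof uses the order of the real line, and Proposition~\ref{prop:counter} below shows that its consequence for bowl-shaped losses has no analog in higher dimensions.

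\citet{Bro92} treats truncated squared error. The entropic inequality of \citet{Efr79}, developed by \citet{ALPC19}, was turned into bounds for $L_r$ losses by \citet{ChOz24}. For absolute error they obtain the constant $\sqrt{\pi/(2e)}$, whereas the Gaussian one is $\sqrt{2/\pi}$. \citet{You26} obtains scalar $L_r$ bounds by H\"older's inequality. \citet{TaKu24} allow arbitrary norms through a reduction to a single linear functional, which yields a bound of the size of $\varsigma$ rather than $\E\,\ell(Z)$. To our knowledge, no earlier multivariate information inequality gives the Gaussian constant for general convex losses.

Some input beyond the Fisher information is unavoidable. Indeed, a compactly supported prior can have finite information, and then the Bayes risk for the loss $(|x|-r)_+$ vanishes when $r$ is large. For quadratic losses, the original inequality remains preferable, since it has no error term.

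Up to a universal constant, tail bounds on the score suffice. Suppose that $\P(|\ip{v}{\rho}|>t)\leq2e^{-t^2/2}$ for all unit vectors $v$ and all $t\geq0$. Then $\rho\cx CZ$ by \citet[Theorem~1.1]{vH25}. Theorem~\ref{th:main}, applied to $CS$, $C\psi$ and $\Lambda/C$, gives $Z/C\cx U-\E U$.

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:proof}

\subsubsection{Overview of the proof}

A \emph{test function} is a convex function $V\in C^2(\R^s)$ with bounded gradient and Hessian. We say that $\rho$ is a \emph{superscore} of $U$ if
\begin{equation}\label{eq:super}
\E\,\Delta V(U)\leq\E\ip{\rho}{\nabla V(U)}\qquad\text{for every test function }V,
\end{equation}
where $\Delta$ is the Laplacian. An integration by parts shows that the vectors of Theorem~\ref{th:main} have this property. The rest of the argument does not involve the model.

\begin{proposition}\label{prop:core}
Let $U$ and $\rho$ be square-integrable random vectors in $\R^s$. If $\rho$ is a superscore of $U$, then $\D(Z,U-\E U)\leq\D(\rho,Z)$.
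\end{proposition}

We add the noise $\sqrt t\,G$ to $U$ and measure its effect in two ways. The superscore limits the speed at which the law of $U$ can spread. On the other hand, the noise removes a definite fraction of the defect $\D(Z,U-\E U)$. The two facts are compatible only if this defect is small.

Differentiating a transport cost along a heat flow goes back to \citet{OtVi00}. \citet{FGP20} combined Gaussian smoothing with convex order to prove Caffarelli's contraction theorem. The law of a score is studied in connection with convex order, for geometric purposes, by \citet{Erc26}.

\subsubsection{Preparations}

Let $\nu=\sum_jw_j\delta_{y_j}$ be a finitely supported probability measure on $\R^s$, and set $|\nu|_2^2=\sum_jw_j|y_j|^2$. Define
\[
\M(Y,\nu)=\sup\E\ip{Y}{\Xi}\,,
\]
where the supremum is over all couplings of $Y$ with $\Xi\sim\nu$. Kantorovich duality \citep{Vil03} states that
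\begin{equation}\label{eq:kanto}
\M(Y,\nu)=\min_{(c_j)}\Bigl\{\E V(Y)+\sum_jw_jc_j\Bigr\}\,,
\qquad\text{where }V(x)=\max_j\bigl\{\ip{x}{y_j}-c_j\bigr\}\,.
\end{equation}
We call a minimizing $V$ a \emph{potential} of $Y$. For such a $V$ and any $Y'$,
\begin{equation}\label{eq:envelope}
\M(Y',\nu)-\M(Y,\nu)\leq\E V(Y')-\E V(Y)\,.
\end{equation}
If $Y$ has a density, then $\nabla V(Y)\sim\nu$.

The next lemma collects standard facts; for (a), compare \citet{WiZh23}. Its proof is in the appendix.

\begin{lemma}\label{lm:D}
\textup{(a)} $\D(Y,Y')=\sup\{\M(Y,\nu)-\M(Y',\nu):|\nu|_2\leq1\}$.

\textup{(b)} $\D$ satisfies the triangle inequality. For any coupling and any $\sigma$-field $\mathcal G\supseteq\sigma(Y)$, one has $\D(Y,Y')\leq\|Y-\E[Y'\mid\mathcal G]\|_2$. For any matrix $B$, one has $\D(BY,BY')\leq\|B\|\op\,\D(Y,Y')$.

\textup{(c)} If $\ell$ is convex with a subgradient $\nabla\ell(Y)\in L^2$, then $\E\,\ell(Y')\geq\E\,\ell(Y)-\D(Y,Y')\,\|\nabla\ell(Y)\|_2$.

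\textup{(d)} Let $H$ be a square-integrable function of a random element $\theta$, and let $Y'$ be independent of $\theta$. If the conditional law of $Y$ given $\theta$ satisfies $\D(Y,Y')\leq\delta$ almost surely, then $\D(H+Y,H+Y')\leq\delta$.
\end{lemma}

We also use the inequality of \citet{Tal96} in the following form. If the law of $Y$ has density at most $1/a$ with respect to that of $Z$, then some coupling satisfies
\begin{equation}\label{eq:T2}
\|Y-Z\|_2\leq\sqrt{2\log(1/a)}\,.
\end{equation}

\subsubsection{The information equality}

The following lemma is a nonlinear form of the identity behind the van Trees inequality. Its proof, also in the appendix, follows \citet{GaSt24} in integrating over $x$ first.

\begin{lemma}\label{lm:info}
Under Assumption~\ref{ass:main}, for every bounded $f\in C^1(\R^s)$ with bounded gradient,
\[
\E\bigl[f(U)\,\sigma\bigr]=\E\bigl[\nabla\psi(\theta)\,\nabla f(U)\bigr]\,.
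\]
\end{lemma}

Multiplying by $\Lambda\T$ gives $\E[f(U)\rho]=\E[A\nabla f(U)]$. Take $f=\partial_jV$ for a test function $V$, keep the $j$-th coordinate, and sum over $j$:
\[
\E\ip{\rho}{\nabla V(U)}=\E\Tr\bigl(A\nabla^2V(U)\bigr)\geq\E\,\Delta V(U)\,.
\]
The inequality holds because $\nabla^2V\succcurlyeq0$ and $A+A\T\succcurlyeq2I_s$. Hence $\rho$ is a superscore of $U$.

\subsubsection{Two estimates along the heat flow}

\begin{lemma}\label{lm:spread}
If $\rho$ is a superscore of $U$, then for all $\nu$ and all $t\geq0$,
\[
\M\bigl(U+\sqrt t\,G,\nu\bigr)\leq\M(U,\nu)+\frac t2\,\M(\rho,\nu)\,.
\]
\end{lemma}

\begin{proof}
The function $m(t)=\M(U+\sqrt t\,G,\nu)$ is continuous on $[0,\infty)$, since $|\M(Y,\nu)-\M(Y',\nu)|\leq|\nu|_2\|Y-Y'\|_2$. Fix $t>0$ and let $V$ be a potential of $U+\sqrt t\,G$. For $u>0$, the function $V_u(x)=\E V(x+\sqrt u\,G)$ is a test function, and $\partial_uV_u=\Delta V_u/2$. By~\eqref{eq:envelope},
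\[
m(u)-m(t)\leq\E V_u(U)-\E V_t(U)\,.
\]
The upper right Dini derivative of $m$ at $t$ is therefore at most
\[
\tfrac12\,\E\,\Delta V_t(U)\leq\tfrac12\,\E\ip{\rho}{\nabla V_t(U)}
=\tfrac12\,\E\bigl\langle\rho,\nabla V(U+\sqrt t\,G)\bigr\rangle\leq\tfrac12\,\M(\rho,\nu)\,.
\]
The last step uses $\nabla V(U+\sqrt t\,G)\sim\nu$. This bound holds at every $t>0$ and $m$ is continuous, so $m(t)-t\,\M(\rho,\nu)/2$ is nonincreasing.
\end{proof}

\begin{lemma}\label{lm:contract}
If $U$ is centered, then for all $t\geq0$,
\[
\D\bigl(\sqrt{1+t}\,Z,\;U+\sqrt t\,G\bigr)\leq\frac{\D(Z,U)}{\sqrt{1+t}}\,.
\]
\end{lemma}

\begin{proof}
Take any coupling of $Z$ and $U$, and write $\E[U\mid Z]=Z+r(Z)$. Then $r(Z)$ is centered. The vector $Z'=Z+\sqrt t\,G$ has the law of $\sqrt{1+t}\,Z$, and
\[
\E\bigl[U+\sqrt t\,G\bigm|Z'\bigr]-Z'=\E[r(Z)\mid Z']\,.
\]
The standard Gaussian vectors $Z$ and $Z'/\sqrt{1+t}$ have correlation $(1+t)^{-1/2}$. By Mehler's formula, conditioning on $Z'$ multiplies the Hermite component of degree $j$ by $(1+t)^{-j/2}$. Since $r$ has no component of degree $0$, we get $\|\E[r(Z)\mid Z']\|_2\leq(1+t)^{-1/2}\|r(Z)\|_2$. Now take the infimum over couplings.
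\end{proof}

\subsubsection{Conclusion}

Property~\eqref{eq:super} is unchanged when $U$ is translated, so we may assume that $\E U=0$. Set $\delta=\D(\rho,Z)$ and $\delta'=\D(Z,U)<\infty$. Let $|\nu|_2\leq1$ and $t>0$. Lemmas~\ref{lm:D}(a), \ref{lm:contract} and~\ref{lm:spread} give
\[
\sqrt{1+t}\;\M(Z,\nu)-\frac{\delta'}{\sqrt{1+t}}
\;\leq\;\M\bigl(U+\sqrt t\,G,\nu\bigr)
\;\leq\;\M(U,\nu)+\frac t2\bigl(\M(Z,\nu)+\delta\bigr)\,.
\]
Since $0\leq1+t/2-\sqrt{1+t}\leq t^2/8$ and $\M(Z,\nu)\leq\sqrt s$, it follows that
\[
\M(Z,\nu)-\M(U,\nu)\leq\frac{\delta'}{\sqrt{1+t}}+\frac{t\delta}2+\frac{t^2\sqrt s}8\,.
\]
The supremum of the left-hand side over $\nu$ is $\delta'$. Therefore
\[
\frac2t\Bigl(1-\frac1{\sqrt{1+t}}\Bigr)\,\delta'\leq\delta+\frac{t\sqrt s}4\,,
\]
and letting $t\downarrow0$ yields $\delta'\leq\delta$. This proves Proposition~\ref{prop:core}, and hence~\eqref{eq:main}.

Finally, for any coupling of $Z$ and $U$,
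\[
\ell(U)\geq\ell(Z)+\ip{\nabla\ell(Z)}{U-\E U-Z}+\ip{\nabla\ell(Z)}{\E U}\,.
\]
The last term has mean zero. Condition the middle term on $Z$, apply the Cauchy--Schwarz inequality, and take the infimum over couplings. This gives~\eqref{eq:loss}.\qed

\section{Losses that are not convex}\label{sec:beyond}

\subsection{Statements}

A loss is bowl-shaped if its sublevel sets are convex and symmetric. The basic example is the indicator of the complement of a ball. Theorem~\ref{th:main} does not extend to such losses.

\begin{proposition}\label{prop:counter}
For every $s\geq2$, there is an instance of Theorem~\ref{th:main} with $A=I_s$ and $\delta=0$ in which $\P(|U|\leq r)>\P(|Z|\leq r)$ for all small $r>0$.
\end{proposition}

However, the error cannot be much smaller than a Gaussian vector with substantial probability.

\begin{theorem}\label{th:dev}
In the setting of Theorem~\ref{th:main}, assume that $\|A\|\op\leq\alpha$ almost surely. Let $\|\cdot\|$ be a seminorm with $\|x\|\leq|x|$. If $u\geq0$ and $\varpi=\P(\|U\|\leq u)>0$, then
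\[
u\geq\E\|Z\|-4\sqrt{\alpha\log(1/\varpi)}-\frac{\delta}{\sqrt\varpi}\,.
\]
\end{theorem}

When $A=I_s$ and $\delta=0$, this says that every estimator satisfies
\[
\P\bigl(\|U\|\leq\E\|Z\|-t\bigr)\leq e^{-t^2/16}\qquad\text{for all }t\geq0\,.
\]
Up to the constant in the exponent, this is the concentration inequality satisfied by $Z$ itself.

\subsection{Proof of Proposition~\ref{prop:counter}}

Let $\phi$ be the density of $Z$. For small $a>0$, let $H$ have density
\[
g(x)=\frac{\phi(x)\exp\bigl((a-|x|)_+^2/2\bigr)}{m_a}\,,\qquad\text{where }m_a=1+O(a^{s+2})\,.
\]
Its score is $-\max(|H|,a)\,H/|H|$. Set $\kappa=\E\max(|Z|,a)/\E|Z|$, so that $1<\kappa=1+O(a^{s+1})$. We claim that this score is dominated by $\kappa Z$ in convex order.

Let $V$ be convex, and let $v(r)$ be its average over the sphere of radius $r$. Then $v$ is convex and nondecreasing. Since $g/\phi$ is a nonincreasing function of $|x|$, the variable $|H|$ is stochastically smaller than $|Z|$. The expectation of $V$ at the score is thus at most $\E v(\max(|Z|,a))$. Considering separately the cases $\kappa r\leq a$ and $\kappa r>a$, we see that
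\[
v(\kappa r)-v\bigl(\max(r,a)\bigr)\geq v'_+(a)\bigl(\kappa r-\max(r,a)\bigr)\,.
\]
At $r=|Z|$, the right-hand side has mean zero. This proves the claim.

Now take no data, $\theta=\kappa H$, $\psi(\theta)=\theta$, $S=0$ and $\Lambda=I_s$. Then $\rho\cx Z$. The density of $U=-\theta$ is continuous, and its value at the origin is
\[
\kappa^{-s}e^{a^2/2}\phi(0)/m_a=\bigl(1+a^2/2+O(a^3)\bigr)\phi(0)\,,
\]
because $s\geq2$. For small $a$, this exceeds $\phi(0)$.\qed

\subsection{Proof of Theorem~\ref{th:dev}}

We tilt the joint law, as in Herbst's argument. Fix $\lambda,\eps>0$. Mollifying the convex function $(\|x\|-u)_+$ gives a smooth $1$-Lipschitz function $\varphi$ such that $0\leq\varphi(x)-(\|x\|-u)_+\leq\eps$. Let $\widetilde\P$ have density $e^{-\lambda\varphi(U)}/a$ with respect to $\P$. This density is at most $1/a$, and $a\geq\varpi e^{-\lambda\eps}$.

Apply Lemma~\ref{lm:info} to the functions $f=e^{-\lambda\varphi}\partial_jV$. As before, we obtain
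\[
\widetilde\E\bigl\langle\rho+\lambda A\nabla\varphi(U),\nabla V(U)\bigr\rangle
=\widetilde\E\Tr\bigl(A\nabla^2V(U)\bigr)\geq\widetilde\E\,\Delta V(U)\,.
\]
So $\widetilde\rho=\rho+\lambda A\nabla\varphi(U)$ is a superscore of $U$ under $\widetilde\P$, and $|\widetilde\rho-\rho|\leq\lambda\alpha$.

Next, take under $\P$ a coupling with $\|\rho-\E[Y\mid\rho]\|_2\leq\delta+\eps$, where $Y$ is standard Gaussian. We may choose $Y$ conditionally independent of $(\theta,X)$ given $\rho$. The tilt depends only on $(\theta,X)$, so $\widetilde\E[Y\mid\theta,X]=\E[Y\mid\rho]$. Under $\widetilde\P$, the law of $Y$ has density at most $1/a$ with respect to that of $Z$. By Lemma~\ref{lm:D}(b) and~\eqref{eq:T2}, the law of $\widetilde\rho$ under $\widetilde\P$ satisfies
\[
\D(\widetilde\rho,Z)\leq\lambda\alpha+\frac{\delta+\eps}{\sqrt a}+\sqrt{2\log(1/a)}\,.
\]
Proposition~\ref{prop:core} gives, as in~\eqref{eq:loss}, that $\widetilde\E\|U\|\geq\E\|Z\|-\D(\widetilde\rho,Z)$.

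On the other hand, the relative entropy of $\widetilde\P$ with respect to $\P$ equals $\log(1/a)-\lambda\widetilde\E\varphi(U)$ and is nonnegative. Hence $\widetilde\E\|U\|\leq u+\lambda^{-1}\log(1/a)$. Combining these bounds and letting $\eps\downarrow0$, we get
\[
\E\|Z\|-u\leq\lambda\alpha+\frac{\log(1/\varpi)}\lambda+\sqrt{2\log(1/\varpi)}+\frac\delta{\sqrt\varpi}\,.
\]
It remains to optimize over $\lambda$ and to note that $\alpha\geq1$ and $2+\sqrt2\leq4$.\qed

\section{Gaussian domination of scores}\label{sec:scores}

\subsection{The score of the model}

The first lemma is a one-sided version of the bound of \citet{LNP15} on the Wasserstein distance in terms of a Stein kernel. Only an upper bound on the kernel is needed.

\begin{lemma}\label{lm:stein}
Let $W$ and $T\geq0$ be square-integrable, and let $\kappa>0$. Assume that every test function satisfies $\E\ip{W}{\nabla V(W)}\leq\E[(\kappa^2+T)\Delta V(W)]$. Then
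\[
\D(W,\kappa Z)\leq\sqrt s\,\|T\|_2/\kappa\,.
\]
\end{lemma}

\begin{proof}
Fix $\nu$ with $|\nu|_2\leq1$. Set $W_t=\sqrt{1-t}\,W+\kappa\sqrt t\,G$ and $m(t)=\M(W_t,\nu)$. For $t\in(0,1)$, let $V$ be a potential of $W_t$ and let $F(x)=\E V(x+\kappa\sqrt t\,G)$. The derivative of $u\mapsto\E V(W_u)$ at $t$ equals
\[
\frac{\kappa^2}2\,\E\,\Delta F\bigl(\sqrt{1-t}\,W\bigr)-\frac1{2\sqrt{1-t}}\,\E\bigl\langle W,\nabla F(\sqrt{1-t}\,W)\bigr\rangle\,.
\]
Apply the hypothesis to $x\mapsto F(\sqrt{1-t}\,x)$, and then integrate by parts in $G$. The derivative is at least
\[
-\frac12\,\E\bigl[T\,\Delta F(\sqrt{1-t}\,W)\bigr]
=-\frac{\E\ip{TG}{\nabla V(W_t)}}{2\kappa\sqrt t}
\geq-\frac{\sqrt s\,\|T\|_2}{2\kappa\sqrt t}\,,
\]
since $\nabla V(W_t)\sim\nu$. By~\eqref{eq:envelope} with $u<t$, this also bounds from below the lower left Dini derivative of the continuous function $m$. Hence $m(0)-m(1)\leq\sqrt s\,\|T\|_2/\kappa$, and Lemma~\ref{lm:D}(a) concludes the proof.
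\end{proof}

Consider a normalized sum of $n$ independent vectors of size $\sqrt s$. The general Wasserstein central limit theorems (\citealp{Bon20,EMZ20}) have an error of order $s/\sqrt n$, and so require $s^2=o(n)$. Domination by $(1+\eps)Z$ occurs much earlier.

\begin{lemma}\label{lm:sum}
Let $Y_1,\ldots,Y_n$ be independent centered vectors in $\R^s$ with $\sum_i\E[Y_iY_i\T]\preccurlyeq I_s$. For all $\eps\in(0,1]$ and $\beta>0$,
\[
\D\Bigl(\sum_iY_i,\,(1+\eps)Z\Bigr)\leq Cs^{3/2}\exp\Bigl(-\frac{\eps^3}{C\beta^2}\Bigr)
+\Bigl(\sum_i\E\bigl[|Y_i|^2\one_{\{|Y_i|>\beta\}}\bigr]\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Replace each $Y_i$ by the centered version of $Y_i\one_{\{|Y_i|\leq\beta\}}$. This preserves the covariance bound and moves the sum by at most the last term in $L^2$. After adjusting constants, it thus suffices to treat the case $|Y_i|\leq\beta$, with $1+3\eps$ in place of $1+\eps$. We may assume that $\beta^2\leq\eps^3$, since the defect is always at most $\sqrt s$.

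Let $W=\sum_iY_i+\sqrt\eps\,G$, so that $\sum_iY_i\cx W$. Let $R_i=Y_i-Y_i'$, where the $Y_i'$ are independent copies of the $Y_i$, and set $g_i=\ip{R_i}{G}/\sqrt\eps$. For a test function $V$, exchangeability gives
\begin{align*}
\E\ip{Y_i}{\nabla V(W)}&=\tfrac12\,\E\ip{R_i}{\nabla V(W)-\nabla V(W-R_i)}\\
&=\tfrac12\int_0^1\E\bigl[R_i\T\nabla^2V(W-uR_i)R_i\bigr]\,\mathrm{d}u
\;\leq\;\tfrac12\,\E\bigl[e^{|g_i|}R_i\T\nabla^2V(W)R_i\bigr]\,.
\end{align*}
In the last step, the shift $-uR_i$ is absorbed into $G$. This change of variables produces the density $\exp(-ug_i-u^2|R_i|^2/(2\eps))\leq e^{|g_i|}$, and the integrand is nonnegative. In addition, $\E\ip{\sqrt\eps\,G}{\nabla V(W)}=\eps\,\E\,\Delta V(W)$. With $\Pi=\frac12\sum_iR_iR_i\T$, the hypothesis of Lemma~\ref{lm:stein} therefore holds for
\[
\kappa^2=\eps+e^\eps(1+\eps)\leq(1+3\eps)^2\,,\qquad
T=e^\eps\bigl(\|\Pi\|\op-1-\eps\bigr)_++\frac12\sum_i|R_i|^2e^{|g_i|}\one_{\{|g_i|>\eps\}}\,.
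\]

The matrix $\Pi$ is a sum of independent positive semi-definite matrices of norm at most $2\beta^2$, and $\E\Pi\preccurlyeq I_s$. The matrix Chernoff inequality \citep[Theorem~1.1]{Tro12} yields, for $u\geq\eps$,
\[
\P\bigl(\|\Pi\|\op\geq1+u\bigr)\leq s\exp\Bigl(-\frac{u^2}{2\beta^2(2+u)}\Bigr)\leq s\exp\Bigl(-\frac{u\eps}{6\beta^2}\Bigr)\,.
\]
So the first term of $T$ has $L^2$ norm at most $C\sqrt s\exp(-\eps^2/(12\beta^2))$.

Given the vectors $R_j$, each $g_i$ is centered Gaussian with variance at most $4\beta^2/\eps\leq4$. By the Cauchy--Schwarz inequality, $e^{|g_i|}\one_{\{|g_i|>\eps\}}$ has conditional $L^2$ norm at most $C\exp(-\eps^3/(32\beta^2))$. Moreover, $\|\Tr\Pi\|_2^2\leq s^2+2\beta^2s\leq3s^2$. Minkowski's inequality, applied conditionally, then bounds the second term of $T$. Altogether $\|T\|_2\leq Cs\exp(-\eps^3/(32\beta^2))$, and Lemma~\ref{lm:stein} gives the result.
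\end{proof}

\subsection{The score of the prior}

Let $\gamma_p$ be the standard Gaussian measure on $\R^p$. For $K\subseteq\R^p$, write $K^+=\{x:\dist(x,K)<1\}$.

\begin{lemma}\label{lm:prior}
Let $K$ be a bounded Borel set with $\gamma_p(K)\geq1/2$. Let $L$ be an invertible $p\times p$ matrix, and let $N=\theta_0+LK^+\subseteq\Theta$. Assume that the model is differentiable along canonical directions on $N$, with bounded Fisher information. Assume also that
\[
\D(\Lambda\T\sigma_\theta,\kappa Z)\leq\delta\qquad\text{under }\P_\theta,\text{ for every }\theta\in N\,.
\]
Then some prior on $N$ meets the requirements of Assumption~\ref{ass:main} and satisfies
\[
\D\Bigl(\Lambda\T\sigma,\sqrt{\kappa^2+\eta^2}\,Z\Bigr)\leq\delta+4\eta\,,\qquad\text{where }\eta=\|L^{-1}\Lambda\|\op\,.
\]
\end{lemma}

\begin{proof}
Let $\chi(x)=(1-\dist(x,K))_+$ and $a=\int\chi^2\,\mathrm{d}\gamma_p\geq1/2$. Let $H$ have density $\chi^2/a$ with respect to $\gamma_p$, and set $\theta=\theta_0+LH$. The prior density is Lipschitz and vanishes on the boundary of $N$.

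The score of $H$ is $\zeta=-H+2\nabla\chi(H)/\chi(H)$. Since $|\nabla\chi|\leq1$, and $\nabla\chi=0$ almost everywhere on $K$, the second term has squared $L^2$ norm at most $4\gamma_p(K^c)/a\leq4$. By~\eqref{eq:T2}, the vector $\zeta$ can be coupled to a standard Gaussian vector within $L^2$ distance $2+\sqrt{2\log2}\leq4$.

The contribution of the prior to $\Lambda\T\sigma$ is $H'=(L^{-1}\Lambda)\T\zeta$. Hence $\D(H',\eta G)\leq4\eta$. Take $Z$ independent of $\theta$. Two applications of Lemma~\ref{lm:D}(d) give
\[
\D(\Lambda\T\sigma,\,H'+\kappa Z)\leq\delta\,,\qquad\D(H'+\kappa Z,\,\eta G+\kappa Z)\leq4\eta\,.
\]
The triangle inequality concludes the proof.
\end{proof}

\section{Direct proof of LAM lower bounds in growing dimension}\label{sec:LAM}

\subsection{General models}

\paragraph{Setting.}
We observe an $n$-sample $X_1,\ldots,X_n$ from $\P_\theta$. The model, the point $\theta_0$, the target $\psi$ and the dimensions $p$ and $s$ may all depend on $n$. Assume that $I_0=\IF(\theta_0)$ is nonsingular and that $\Psi=\nabla\psi(\theta_0)$ exists and has rank $s$. Set
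\[
\Gamma=\Psi\T I_0^{-1}\Psi\,,\qquad B=I_0^{-1}\Psi\Gamma^{-1/2}\,,\qquad Y_\theta=B\T\sigma_\theta\,.
\]
Thus $\Gamma$ is the efficient covariance matrix, and $Y_{\theta_0}$ is the standardized efficient influence function. For each $n$, choose a bounded Borel set $K\subseteq\R^p$ with $\gamma_p(K)\geq1/2$, and define
\[
N_c=\theta_0+\frac c{\sqrt n}\,I_0^{-1/2}K^+\,.
\]
For instance, $K$ may be the centered ball of radius $\sqrt{2p}$, or the centered cube of half-side $\sqrt{2\log(4p)}$.

\begin{assumption}\label{ass:LAM}
For each $c>0$ and all large $n$, the set $N_c$ is contained in $\Theta$. On $N_c$, the model is differentiable along canonical directions, $\psi$ is nice, and $\psi$, $\nabla\psi$ and $\IF$ are bounded (by quantities that may depend on $n$). Moreover, uniformly over $\theta\in N_c$ as $n\to\infty$:
\begin{itemize}
\item[(A1)] $\|B\T\nabla\psi(\theta)\Gamma^{-1/2}-I_s\|\op\to0$, wherever $\nabla\psi$ exists;
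\item[(A2)] $\|B\T\IF(\theta)B\|\op\leq1+o(1)$;
\item[(A3)] $\E_\theta\bigl[|Y_\theta|^2\,\one_{\{|Y_\theta|^2>an/\log(2s)\}}\bigr]\to0$ for every $a>0$.
\end{itemize}
\end{assumption}

\paragraph{Derivation.}
Fix $\eps\in(0,1]$ and $c\geq5/\eps$. The product model is differentiable along canonical directions, and its score is the sum of the individual scores \citep[Section~4]{GaSt24}. Multiplying this score by $\Lambda_0\T$, where $\Lambda_0=B/\sqrt n$, gives
\[
W_\theta=\frac1{\sqrt n}\sum_{i=1}^nY_\theta(X_i)\,.
\]
By (A2), Lemma~\ref{lm:sum} applies for large $n$ to $W_\theta/(1+\eps/6)$. We use it with $\eps/6$ in place of $\eps$ and with $\beta^2=a/\log(2s)$. The first term of the bound tends to $0$ as $a\downarrow0$, uniformly in $s$. For fixed $a$, the second term tends to $0$ by (A3). Since $(1+\eps/6)^2\leq1+\eps/2$, we obtain
\begin{equation}\label{eq:Wtheta}
\sup_{\theta\in N_c}\D\bigl(W_\theta,(1+\eps/2)Z\bigr)\longrightarrow0\,.
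\end{equation}

Now use Lemma~\ref{lm:prior} with $L=cI_0^{-1/2}/\sqrt n$. As $B\T I_0B=I_s$, we have $\eta=1/c$. We obtain a prior on $N_c$ such that, for large $n$,
\[
\D(\Lambda_0\T\sigma,\kappa Z)\leq4/c+o(1)\leq\eps\,,\qquad\text{where }\kappa^2=(1+\eps/2)^2+c^{-2}<(1+\eps)^2\,.
\]
Take $\Lambda=\Lambda_0/\kappa$, and multiply both the estimator and the target by $(1+\eps)\sqrt n\,\Gamma^{-1/2}$. Then $\delta\leq\eps$ and
\[
A=\frac{1+\eps}\kappa\,B\T\nabla\psi(\theta)\Gamma^{-1/2}\,.
\]
By (A1), for large $n$ we have $A+A\T\succcurlyeq2I_s$ and $\|A\|\op\leq4$.

We may now apply~\eqref{eq:loss}, \eqref{eq:norm} and Theorem~\ref{th:dev}, and bound each average over the prior by the worst case over $N_c$. The truncation of Remark~\ref{rk:trunc} removes the moment assumption on the estimator in all three bounds. This proves the following result.

\begin{theorem}\label{th:LAM}
Under Assumption~\ref{ass:LAM}, let $\eps\in(0,1]$ and $c\geq5/\eps$. There exists $n_0$ such that the following holds for all $n\geq n_0$ and all statistics $S_n$, where $Z_\Gamma=\Gamma^{1/2}Z$.

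\textup{(i)} For every even convex $\ell:\R^s\to[0,\infty)$ with $\nabla\ell(Z_\Gamma)\in L^2$,
\[
\sup_{\theta\in N_c}\E_\theta\,\ell\Bigl((1+\eps)\sqrt n\,\bigl(S_n-\psi(\theta)\bigr)\Bigr)
\geq\E\,\ell(Z_\Gamma)-\eps\,\bigl\|\Gamma^{1/2}\nabla\ell(Z_\Gamma)\bigr\|_2\,.
\]

\textup{(ii)} For every norm $\|\cdot\|$ on $\R^s$,
\[
\sup_{\theta\in N_c}\sqrt n\;\E_\theta\|S_n-\psi(\theta)\|\geq(1-3\eps)\,\E\|Z_\Gamma\|\,.
\]

\textup{(iii)} For every norm and every $\varpi\in(0,1)$, with $\varsigma=\max_{|x|=1}\|\Gamma^{1/2}x\|$,
\[
\inf_{\theta\in N_c}\P_\theta\Bigl((1+\eps)\sqrt n\,\|S_n-\psi(\theta)\|\leq\E\|Z_\Gamma\|-\varsigma\bigl(8\sqrt{\log(1/\varpi)}+\varpi^{-1/2}\bigr)\Bigr)\leq\varpi\,.
\]
\end{theorem}

\begin{corollary}\label{cor:fixed}
Let the model, $\psi$ and $\theta_0$ be fixed, with $I_0$ nonsingular and $\Psi$ of rank $s$. On a neighborhood of $\theta_0$, assume that the model is differentiable along canonical directions, that $\psi$ is nice and bounded, and that the laws of $|\sigma_\theta|^2$ under $\P_\theta$ are uniformly integrable. Assume that $\nabla\psi$ and $\IF$ are continuous at $\theta_0$. Then, for every even convex $\ell:\R^s\to[0,\infty)$ and all statistics $S_n$,
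\[
\lim_{c\to\infty}\,\liminf_{n\to\infty}\,\sup_{\sqrt n|\theta-\theta_0|\leq c}\E_\theta\,\ell\Bigl(\sqrt n\bigl(S_n-\psi(\theta)\bigr)\Bigr)\geq\E\,\ell(Z_\Gamma)\,.
\]
\end{corollary}

\begin{proof}
Assumption~\ref{ass:LAM} holds with a fixed ball $K$. If $\ell$ is Lipschitz, apply (i) to $\ell(\cdot/(1+\eps))$ and let $\eps\downarrow0$. In general, $\ell$ is the increasing limit of the even, convex and Lipschitz functions $\inf_y\{\ell(y)+j|\cdot-y|\}$.
\end{proof}

\paragraph{Comments.}
Conditions (A1) and (A2) ask that the derivative of the target and the Fisher information be stable on $N_c$. Condition (A3) is Lindeberg's condition when $s$ is fixed. When $|Y_\theta|^2=O(s)$ uniformly, it holds as soon as $s\log(2s)=o(n)$. No second derivative of the model appears, and $n_0$ depends neither on the estimator nor on the loss.

The constant in (ii) is the right one. By~\eqref{eq:Wtheta}, Lemma~\ref{lm:D}(c) and~\eqref{eq:norm}, the linear term $\Gamma^{1/2}W_\theta$ has expected norm at most $(1+o(1))\E\|Z_\Gamma\|$. The bound is therefore attained by any estimator whose normalized error equals this term up to a remainder that is negligible in expected norm.

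In high dimension one often has $\varsigma=o(\E\|Z_\Gamma\|)$, for example for the supremum norm with $\Gamma=I_s$ and $s\to\infty$. Then (iii) shows that the lower bound holds with probability tending to one. This also handles bounded losses that are increasing functions of the norm.

Corollary~\ref{cor:fixed} extends the LAM theorem of \citet{GaSt24} from quadratic forms to all even convex losses, at the price of uniform integrability and of the rank condition. It does not assume local asymptotic normality. We do not know whether it holds for all bowl-shaped losses under the same assumptions. Proposition~\ref{prop:counter} shows that Gaussian domination of the score cannot by itself settle this question.

\subsection{Covariance matrices}

The method can also apply when $s$ is much larger than $n$. Let $X_1,\ldots,X_n$ be independent with law $\cN(0,\Sigma)$ on $\R^k$, and let $\widehat\Sigma=n^{-1}\sum_iX_iX_i\T$. We identify the symmetric $k\times k$ matrices, equipped with the Frobenius inner product, with $\R^s$ for $s=k(k+1)/2$. Thus $Z$ is now a symmetric Gaussian matrix.

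\begin{theorem}\label{th:cov}
For all $k\leq n$ and every norm on the symmetric matrices, with $r_n=\sqrt{2/n}\;\E\|Z\|$,
\[
\Bigl(1-C\bigl(\tfrac kn\bigr)^{1/4}\Bigr)r_n
\leq\inf_S\sup_{0\prec\Sigma\preccurlyeq I_k}\E_\Sigma\|S-\Sigma\|
\leq\sup_{0\prec\Sigma\preccurlyeq I_k}\E_\Sigma\|\widehat\Sigma-\Sigma\|
\leq\Bigl(1+C\bigl(\tfrac kn\bigr)^{1/2}\Bigr)r_n\,.
\]
\end{theorem}

\begin{proof}
Set $x=\sqrt{k/n}$, $\Sigma_0=\Sigma^{-1/2}\widehat\Sigma\,\Sigma^{-1/2}$ and $W=\sqrt{n/2}\,(\Sigma_0-I_k)$. The law of $W$ does not depend on $\Sigma$. Gaussian integration by parts in the vectors $\Sigma^{-1/2}X_i$ gives, for symmetric $M$ and bounded $f\in C^1$ with bounded gradient,
\[
\E\bigl[\ip{W}{M}f(W)\bigr]=\E\bigl\langle(\Sigma_0M+M\Sigma_0)/2,\,\nabla f(W)\bigr\rangle\,.
\]
The map $M\mapsto(\Sigma_0M+M\Sigma_0)/2$ has norm at most $\|\Sigma_0\|\op$. Summing over an orthonormal basis, we see that Lemma~\ref{lm:stein} applies with $\kappa=1+2x$ and $T=(\|\Sigma_0\|\op-\kappa^2)_+$.

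By \citet[Theorem~II.13]{DaSz01}, we have $\P(\|\Sigma_0\|\op^{1/2}>1+x+t/\sqrt n)\leq e^{-t^2/2}$. Hence $\zeta=\sqrt n\,(\|\Sigma_0\|\op^{1/2}-\kappa)_+$ satisfies $\P(\zeta>t)\leq e^{-(k+t^2)/2}$. Since $T=2\kappa\zeta/\sqrt n+\zeta^2/n$, we get $\|T\|_2\leq Ce^{-k/4}/\sqrt n$. Therefore
\begin{equation}\label{eq:wishart}
\D\bigl(W,(1+2x)Z\bigr)\leq Cx\,.
\end{equation}

For the upper bound, write $\widehat\Sigma-\Sigma=\sqrt{2/n}\,\Sigma^{1/2}W\Sigma^{1/2}$. The map $M\mapsto\Sigma^{1/2}M\Sigma^{1/2}$ is a contraction, so~\eqref{eq:wishart} remains true with $\Sigma^{1/2}W\Sigma^{1/2}$ in place of $W$. Lemma~\ref{lm:D}(c) and~\eqref{eq:norm} give the claim.

For the lower bound, we may assume that $a=\sqrt x\leq1/4$. The largest eigenvalue of $Z$ is a $1$-Lipschitz function with mean at most $\sqrt{2k}$ \citep[Theorem~II.11]{DaSz01}. By Gaussian concentration, $K=\{M:\|M\|\op\leq\sqrt{2k}+2\}$ has Gaussian measure at least $1-2e^{-2}>1/2$. All matrices in
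\[
N=(1-a)I_k+\frac a{5\sqrt k}\,K^+
\]
have their eigenvalues in $(1-2a,1)$.

Let $\Lambda_0$ be $\sqrt{2/n}$ times the identity. The score of the sample, multiplied by $\Lambda_0$, equals $\Sigma^{-1/2}W\Sigma^{-1/2}$. By~\eqref{eq:wishart}, its defect with respect to $(1+2x)(1-2a)^{-1}Z$ is at most $Cx$ for $\Sigma\in N$. Lemma~\ref{lm:prior} applies with $\eta=5\sqrt2\,x/a\leq8\sqrt x$. It provides a prior on $N$ such that $\D(\Lambda_0\sigma,\kappa'Z)\leq C\sqrt x$, for some $1\leq\kappa'\leq1+C\sqrt x$. Finally, apply~\eqref{eq:loss}, \eqref{eq:norm} and Remark~\ref{rk:trunc} with $\Lambda=\Lambda_0/\kappa'$ and the target $\kappa'\sqrt{n/2}\,\Sigma$.
\end{proof}

\citet{MaWu15} determined this minimax risk up to constant factors for unitarily invariant norms. Theorem~\ref{th:cov} gives the exact constant for all norms when $k=o(n)$. For comparison, $W$ is close to $Z$ in total variation only when $k^3=o(n)$ \citep{BDER16}.

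The range $k=o(n)$ cannot be enlarged. For the Frobenius norm, a suitable convex combination of $\widehat\Sigma$ and $I_k/2$ has maximal mean squared error at most $k(k+1)/(n+4k+4)$. This beats $r_n^2\sim k^2/n$ by a constant factor when $k/n$ stays bounded away from $0$.

\appendix
\section*{Appendix: Proofs of Lemmas~\ref{lm:D} and~\ref{lm:info}}

\begin{proof}[Proof of Lemma~\ref{lm:D}]
(a) Glue a coupling $(Y,\Xi)$ and a coupling $(Y,Y')$ so that $\Xi$ and $Y'$ are conditionally independent given $Y$. Then
\[
\E\ip{Y}{\Xi}-\E\ip{Y'}{\Xi}\leq|\nu|_2\,\bigl\|Y-\E[Y'\mid Y]\bigr\|_2\,.
\]
So the supremum in (a) is at most $\D(Y,Y')$.

Conversely, as the coupling varies, the functions $h(y)=\E[Y'\mid Y=y]$ form a bounded convex subset of $L^2$ of the law of $Y$. The distance from the identity to this set is $\D(Y,Y')$. By separation in a Hilbert space,
\[
\D(Y,Y')=\sup_{\|g(Y)\|_2\leq1}\Bigl\{\E\ip{g(Y)}{Y}-\sup_h\E\ip{g(Y)}{h(Y)}\Bigr\}\,.
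\]
By density, we may restrict $g$ to take finitely many values. Let $\nu$ be the law of $g(Y)$. The first term is at most $\M(Y,\nu)$, and the inner supremum equals $\M(Y',\nu)$ by gluing along $g(Y)$.

(b) The triangle inequality follows from (a). The second claim follows from Jensen's inequality, by conditioning on $Y$. The third follows from the second with $\mathcal G=\sigma(Y)$.

(c) Take expectations in $\ell(Y')\geq\ell(Y)+\ip{\nabla\ell(Y)}{Y'-Y}$, conditioning the last term on $Y$.

(d) Let $|\nu|_2\leq1$, and let $V$ be a potential of $H+Y'$, with constants $c(y_j)=c_j$. Take any $\Xi\sim\nu$ defined jointly with $(\theta,Y)$, and let $\nu_\theta$ be its conditional law given $\theta$. For all $y$, we have $\ip{y}{\Xi}\leq V(H+y)+c(\Xi)-\ip{H}{\Xi}$. Together with (a), applied conditionally, this gives
\[
\E\bigl[\ip{Y}{\Xi}\bigm|\theta\bigr]\leq\M(Y',\nu_\theta)+\delta|\nu_\theta|_2
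\leq\E\bigl[V(H+Y')+c(\Xi)-\ip{H}{\Xi}\bigm|\theta\bigr]+\delta|\nu_\theta|_2\,.
\]
Since $\E|\nu_\theta|_2\leq1$, we obtain $\E\ip{H+Y}{\Xi}\leq\M(H+Y',\nu)+\delta$ from~\eqref{eq:kanto}. We conclude by (a).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:info}]
By dominated convergence, we may assume that $S$ takes finitely many values. Fix such a value $v$, the event $F=\{S=v\}$ and a coordinate $i$. On the open set $\{q>0\}$, define
\[
\Phi(\theta)=q(\theta)\,\P_\theta(F)\,f\bigl(v-\psi(\theta)\bigr)\,.
\]
Differentiability of $\xi_\theta$ in $L^2(\mu)$ along $e_i$ implies that $\partial_i\P_\theta(F)=\E_\theta[\one_F\,\sigma_{\theta,i}]$ at every point of $\{q>0\}$ \citep[Section~2.3]{GaSt24}. This derivative is bounded in modulus by $(\Tr\IF(\theta))^{1/2}$.

By Fubini's theorem, almost every line parallel to $e_i$ has the following two properties. Along it, $q$ and $\psi$ are locally absolutely continuous. The function $|\partial_iq|+q\,(1+\Tr\IF+|\nabla\psi|)$ is integrable on its intersection with $\{q>0\}$. Fix such a line, and let $\mathcal J$ be a connected component of this intersection.

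As $q$ is continuous and positive on $\mathcal J$, the function $\theta_i\mapsto\P_\theta(F)$ is differentiable everywhere on $\mathcal J$ with a locally integrable derivative. It is therefore locally absolutely continuous \citep[Theorem~7.21]{Rud87}. So is $\Phi$, and its derivative
\[
\partial_i\Phi(\theta)=q(\theta)\,\E_\theta\Bigl[\one_F\Bigl(f(U)\,\sigma_i-\bigl(\nabla\psi(\theta)\nabla f(U)\bigr)_i\Bigr)\Bigr]
\]
is integrable on $\mathcal J$.

We have $|\Phi|\leq q\sup|f|$. The density $q$ tends to $0$ at a finite endpoint of $\mathcal J$, and its lower limit is $0$ at an infinite endpoint. Hence $\partial_i\Phi$ integrates to $0$ over $\mathcal J$. Summing over the components, integrating over the lines and summing over $v$ gives the $i$-th coordinate of the stated equality.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem[Aras et~al.(2019)]{ALPC19}
Aras, E., Lee, K.-Y., Pananjady, A. and Courtade, T.~A. (2019). A family of Bayesian Cram\'er--Rao bounds, and consequences for log-concave priors. arXiv:1902.08582.

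\bibitem[Bonis(2020)]{Bon20}
Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178, 827--860.

\bibitem[Brown(1992)]{Bro92}
Brown, L.~D. (1992). An information inequality for the Bayes risk under truncated squared error loss. Technical report, Cornell University.

\bibitem[Bubeck et~al.(2016)]{BDER16}
Bubeck, S., Ding, J., Eldan, R. and R\'acz, M.~Z. (2016). Testing for high-dimensional geometry in random graphs. \emph{Random Structures Algorithms} 49, 503--532.

\bibitem[Chen and \"Ozg\"ur(2024)]{ChOz24}
Chen, W.-N. and \"Ozg\"ur, A. (2024). $L_q$ lower bounds on distributed estimation via Fisher information. arXiv:2402.01895.

\bibitem[Davidson and Szarek(2001)]{DaSz01}
Davidson, K.~R. and Szarek, S.~J. (2001). Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces I}, 317--366. North-Holland.

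\bibitem[Efroimovich(1979)]{Efr79}
Efroimovich, S.~Y. (1979). Information contained in a sequence of observations. \emph{Probl. Inf. Transm.} 15, 178--189.

\bibitem[Eldan et~al.(2020)]{EMZ20}
Eldan, R., Mikulincer, D. and Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48, 2494--2524.

\bibitem[Ercan(2026)]{Erc26}
Ercan, E. (2026). Vector balancing in convex order. arXiv:2609.38228.

\bibitem[Fathi et~al.(2020)]{FGP20}
Fathi, M., Gozlan, N. and Prod'homme, M. (2020). A proof of the Caffarelli contraction theorem via entropic regularization. \emph{Calc. Var. Partial Differential Equations} 59, 96.

\bibitem[Gassiat and Stoltz(2024)]{GaSt24}
Gassiat, E. and Stoltz, G. (2024). The van Trees inequality in the spirit of H\'ajek and Le Cam. \emph{Statist. Sci.} 39, 644--653.

\bibitem[Gill and Levit(1995)]{GiLe95}
Gill, R.~D. and Levit, B.~Y. (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli} 1, 59--79.

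\bibitem[Gozlan et~al.(2017)]{GRST17}
Gozlan, N., Roberto, C., Samson, P.-M. and Tetali, P. (2017). Kantorovich duality for general transport costs and applications. \emph{J. Funct. Anal.} 273, 3327--3405.

\bibitem[H\'ajek(1972)]{Haj72}
H\'ajek, J. (1972). Local asymptotic minimax and admissibility in estimation. In \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.} 1, 175--194.

\bibitem[Klaassen(1989)]{Kla89}
Klaassen, C.~A.~J. (1989). Estimators and spread. \emph{Ann. Statist.} 17, 859--867.

\bibitem[Ledoux et~al.(2015)]{LNP15}
Ledoux, M., Nourdin, I. and Peccati, G. (2015). Stein's method, logarithmic Sobolev and transport inequalities. \emph{Geom. Funct. Anal.} 25, 256--306.

\bibitem[Ma and Wu(2015)]{MaWu15}
Ma, Z. and Wu, Y. (2015). Volume ratio, sparsity, and minimaxity under unitarily invariant norms. \emph{IEEE Trans. Inform. Theory} 61, 6939--6956.

\bibitem[Otto and Villani(2000)]{OtVi00}
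Otto, F. and Villani, C. (2000). Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 361--400.

\bibitem[Rudin(1987)]{Rud87}
Rudin, W. (1987). \emph{Real and Complex Analysis}, 3rd ed. McGraw-Hill.

\bibitem[Strassen(1965)]{Str65}
Strassen, V. (1965). The existence of probability measures with given marginals. \emph{Ann. Math. Statist.} 36, 423--439.

\bibitem[Takatsu and Kuchibhotla(2024)]{TaKu24}
Takatsu, K. and Kuchibhotla, A.~K. (2024). Generalized van Trees inequality: local minimax bounds for non-smooth functionals and irregular statistical models. arXiv:2405.06437.

\bibitem[Talagrand(1996)]{Tal96}
Talagrand, M. (1996). Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 587--600.

\bibitem[Tropp(2012)]{Tro12}
Tropp, J.~A. (2012). User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 389--434.

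\bibitem[van der Vaart(1998)]{vdV98}
van der Vaart, A.~W. (1998). \emph{Asymptotic Statistics}. Cambridge University Press.

\bibitem[van Handel(2025)]{vH25}
van Handel, R. (2025). On the subgaussian comparison theorem. arXiv:2512.18588.

\bibitem[van Trees(1968)]{vT68}
van Trees, H.~L. (1968). \emph{Detection, Estimation, and Modulation Theory, Part I}. Wiley.

\bibitem[Villani(2003)]{Vil03}
Villani, C. (2003). \emph{Topics in Optimal Transportation}. American Mathematical Society.

\bibitem[Wiesel and Zhang(2023)]{WiZh23}
Wiesel, J. and Zhang, E. (2023). An optimal transport-based characterization of convex order. \emph{Depend. Model.} 11.

\bibitem[Young(2026)]{You26}
Young, E.~H. (2026). The augmented van Trees inequality. arXiv:2603.04686.

\end{thebibliography}

\end{document}
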